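\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[linktocpage]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem*{que}{Question}

\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\TT{\mathbb{T}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cC{\mathcal{C}}
\newcommand\cS{\mathcal{S}}
\newcommand\Hv{H_{\rm vir}}
\newcommand\tX{\widetilde{X}}
\newcommand\tC{\widetilde{C}}
\newcommand\tr{{\rm tr}}
\newcommand\lk{{\rm lk}}
\newcommand\SO{{\rm SO}}

\begin{document}

\title[Hypersurfaces and the cohomology of hyperbolic manifolds]{Hypersurfaces and the cohomology ring of arithmetic hyperbolic manifolds}
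\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give generators and relations for the cohomology ring of the tower of finite covers of a compact arithmetic hyperbolic manifold of simplest type. The ring is generated by the classes of hypersurfaces, and all multiplicative relations follow from the vanishing of the product of two disjoint hypersurfaces. In particular every rational class, in every degree, is dual to a combination of complete intersections in a finite cover. This is a special case of a theorem on cubulated hyperbolic groups, which has the same form as the Bloch--Kato conjecture.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Hodge type theorems for hyperbolic manifolds}
An arithmetic hyperbolic manifold of dimension $p$ is of {\it simplest type} if it comes from a quadratic form over a totally real field, of signature $(p,1)$ at one real place and definite at the others. Millson \cite{Mi76} showed that such a manifold has finite covers containing non-separating totally geodesic hypersurfaces. Intersecting totally geodesic hypersurfaces, one obtains {\it special cycles} in every codimension.

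A converse was proved by Bergeron, Millson and Moeglin \cite{BMM} for compact manifolds, and by Bergeron, Li, Millson and Moeglin \cite{BLMM} for non-compact ones: if $Y$ is a congruence manifold and $r<p/3$, then special cycles span $H^r(Y,\QQ)$. The corresponding theorem for $\SO(19,2)$ settles the Noether--Lefschetz conjecture for K3 surfaces. The proof uses the theta correspondence and Arthur's classification. It says nothing about non-congruence manifolds, and the bound $p/3$ is conjectured in these papers to be sharp. This leaves the following problem.

\begin{que}
{\it Can all the cohomology of $Y$, in every degree, be built from hypersurfaces? If so, what are the relations?}
\end{que}

We answer both parts, allowing arbitrary finite covers and hypersurfaces which need not be totally geodesic. By a {\it hypersurface} we mean a closed, embedded, cooriented submanifold of codimension one, possibly disconnected.

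\begin{theorem}\label{generators}
Let $Y$ be a compact arithmetic hyperbolic manifold of simplest type, congruence or not. There is a finite cover $Y'\to Y$ such that the image of $H^\bullet(Y,\ZZ)$ in $H^\bullet(Y',\ZZ)$ lies in the subring generated by $H^1(Y',\ZZ)$.

In particular, for every $r\geq 1$, the space $H^r(Y,\QQ)$ is spanned by the classes of the cycles
$$\Sigma_1\cap\dots\cap\Sigma_r\longrightarrow Y,$$
where $\Sigma_1,\dots,\Sigma_r$ are transverse hypersurfaces in $Y'$.
\end{theorem}

This includes the middle degrees, where the tempered automorphic representations contribute. In the second assertion one may also ask that each $\pi_1(\Sigma_i)$ map into a convex cocompact subgroup of infinite index; see Proposition \ref{thin}.

\subsection{The relations}
Two disjoint hypersurfaces have cup product zero. Our second result says that, in the tower of finite covers, there are no other relations.

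\begin{theorem}\label{relations}
Let $Y$ be as in Theorem \ref{generators}, and let $Y'$ run over its connected pointed finite covers. Then the ring $\varinjlim H^\bullet(Y',\ZZ)$ is the quotient of the tensor algebra of $\varinjlim H^1(Y',\ZZ)$ by the ideal generated by the tensors
$$[\Sigma]\otimes[\Sigma'],\qquad \Sigma,\Sigma'\subset Y'\ \mbox{ disjoint hypersurfaces}.$$
\end{theorem}

For instance, a product of $p+1$ classes of degree one vanishes as a formal consequence of the disjointness of pairs of hypersurfaces.

\subsection{General results for cubulated groups}
Both theorems follow from a statement about groups. For a group $\Gamma$ put
$$\Hv^\bullet(\Gamma)=\varinjlim_{\Gamma'}H^\bullet(\Gamma',\ZZ),$$
where $\Gamma'$ runs over the subgroups of finite index. Call $a,b\in\Hv^1(\Gamma)$ {\it disjoint} if, on some $\Gamma'$, the homomorphism $(a,b):\Gamma'\to\ZZ^2$ lifts through the abelianization map $F_2\to\ZZ^2$ of the free group $F_2=\langle x,y\rangle$. Define
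$$K^\bullet(\Gamma)=\Big(\bigoplus_{r\geq0}\Hv^1(\Gamma)^{\otimes r}\Big)\Big/\big(a\otimes b\ :\ a,b\mbox{ disjoint}\big).$$
Since $H^2(F_2,\ZZ)=0$, the cup product gives a ring homomorphism
$$h:K^\bullet(\Gamma)\longrightarrow\Hv^\bullet(\Gamma).$$
A group is {\it cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Our main result is:

\begin{theorem}\label{main}
If $\Gamma$ is a cubulated word-hyperbolic group, then $h$ is an isomorphism.
\end{theorem}

Cocompact arithmetic lattices of simplest type are cubulated \cite{BHW,BW}. So are the fundamental groups of all closed hyperbolic $3$-manifolds \cite{KM,BW}, and Theorems \ref{generators} and \ref{relations} hold for these too. The ring $K^\bullet(\Gamma)$ is modelled on the Milnor $K$-theory of a field \cite{Mil}, with disjointness in place of the Steinberg relation. Theorem \ref{main} is then the analogue of the norm residue isomorphism \cite{Vo}.

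\begin{remark}
The cubulation cannot be dropped. A cocompact lattice in ${\rm Sp}(n,1)$, $n\geq2$, is word-hyperbolic and has $\Hv^1=0$ by property (T), while $\Hv^{4n}\neq0$. Our method uses compactness and has no control over the congruence topology. It gives nothing for cusped manifolds or for the Shimura varieties of \cite{BLMM}.
\end{remark}

\subsection{Earlier work}
Products of theta classes in congruence towers were studied by Bergeron \cite{Be}, who proved virtual non-vanishing results. For certain ball quotients, Stover and Toledo \cite{ST} used theta series to write classes of degree two as sums of cup products. In the top degree, the rational form of Theorem \ref{generators} follows from virtual domination of the torus. This was proved by Gaifullin \cite{Ga} for manifolds built from a compact right-angled polytope, and by Sun \cite{Su} in dimension three. We know of no earlier result on generation in all degrees and dimensions, or on the relations.

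From cubical geometry we use Agol's theorem \cite{Ag} and the virtual retractions of Haglund and Wise \cite{HW}. The covers in Lemma \ref{girth} and the maps $\rho_A$ in Proposition \ref{identity} are versions of their canonical completion and retraction. Virtual retractions were applied to the homology of arithmetic hyperbolic manifolds in \cite{BHW}.

\subsection{Outline}
Write $\Gamma$, virtually, as the fundamental group of a special cube complex $X$. If every subspace of $X$ were a virtual retract, Theorem \ref{main} would follow from the Pontryagin--Thom construction. We show that one may argue as if this were so.

In Section 3 we write the identity of $X$ as a linear combination of correspondences $X\leftarrow X'\rightarrow X$. The first map is a finite cover, and the second collapses all hyperplanes except a sparse family. This identity holds both in cohomology and in $K^\bullet(\Gamma)$. In Section 4 we show that such a map pulls any given subspace back to a quasiconvex one; only this step needs hyperbolicity. Section 5 contains the Pontryagin--Thom argument. The theorems are proved in Section 6.

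\section{Notations and Conventions}

\subsection{Special cube complexes}\label{special}
In this paper a {\it special} cube complex is a compact, connected, non-positively curved cube complex such that:
\begin{enumerate}[(S1)]
\item its hyperplanes are embedded and two-sided;
\item distinct half-edges at a vertex are dual to distinct hyperplanes;
\item if two hyperplanes cross, any two half-edges dual to them at a common vertex form the corner of a square.
\end{enumerate}
These conditions pass to connected finite covers and to the cubical subdivision. We use three known results.
\begin{enumerate}[(F1)]
\item A cubulated word-hyperbolic group has a finite index subgroup which is the fundamental group of a special cube complex (\cite[Theorem 1.1]{Ag} and \cite[\S3]{HW}).
\item If $X$ is special and $\pi_1(X)$ is word-hyperbolic, then every quasiconvex subgroup of $\pi_1(X)$ is separable, and is a retract of a finite index subgroup \cite[Theorem 1.3 and \S7]{HW}.
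\item If $X$ is special, then $\pi_1(X)$ is good in the sense of Serre \cite[\S3]{MZ}. Hence every class in $H^r(X,\ZZ/k)$, $r\geq1$, vanishes on some finite cover.
\end{enumerate}
We write $\tX$ for the universal cover of $X$. Distances are measured in the $1$-skeleton. We freely use the Helly property: finitely many pairwise intersecting convex subcomplexes of a CAT(0) cube complex have a common vertex.

\subsection{Coefficients}\label{coefficients}
Let $X$ be special and $\Gamma=\pi_1(X)$. The group $\Hv^1(\Gamma)$ is torsion-free. It is divisible, as one sees by restricting a homomorphism to its kernel modulo $k$. By (F3) and the Bockstein sequence, $\Hv^r(\Gamma)$ is also uniquely divisible for $r\geq2$. So for $r\geq1$ both $K^r(\Gamma)$ and $\Hv^r(\Gamma)$ are $\QQ$-vector spaces, and
$$\Hv^r(\Gamma)=\varinjlim H^r(\Gamma',\QQ).$$
From now on $r\geq1$, and cohomology has rational coefficients unless we say otherwise.

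Every class $a\in\Hv^1(\Gamma)$ is disjoint from itself, by the lift $\gamma\mapsto(xy)^{a(\gamma)}$. Hence $a^2=0$ in $K^\bullet(\Gamma)$, and classes of degree one anticommute.

\subsection{Traces}\label{traces}
Finite covers need not be connected. Over a disconnected base, their degree may vary and may be zero.

Let $\pi:X'\to X$ be a finite cover. There are $\deg\pi$ {\it lifts} $\ell:\tX\to X'$ of the universal covering map. Each factors through $\tX/\Gamma'$ for some $\Gamma'$ of finite index, and so defines maps
$$\ell^*:H^r(X')\to\Hv^r(\Gamma),\qquad \ell^*:H^1(X')^{\otimes r}\to K^r(\Gamma).$$
In both cases we put $\tr=\sum_\ell\ell^*$. The two traces are compatible with $h$, and the first is induced by the usual transfer $\pi_*$. If $\nu:X''\to X'$ is a further finite cover, then summing over the lifts which lie above a given lift to $X'$ gives
\begin{equation}\label{projection}
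\tr(\theta\otimes\nu^*u_2\otimes\dots\otimes\nu^*u_r)=\tr(\nu_*\theta\otimes u_2\otimes\dots\otimes u_r)
\end{equation}
for $\theta\in H^1(X'')$ and $u_i\in H^1(X')$.

\subsection{\'Etale spaces}
An {\it \'etale space} over a finite complex $X$ is a second countable Hausdorff space $V$ with a local homeomorphism $q:V\to X$. Summation over the fibres defines $q_!:H^\bullet_c(V)\to H^\bullet(X)$. In the same way, a map $\psi:V\to V'$ over $X$ defines $\psi_!:H^\bullet_c(V)\to H^\bullet_c(V')$. These maps satisfy the projection formula and commute with proper base change. For a map $f:X'\to X$ of finite complexes we write $f^*V=V\times_XX'$. The notation $V\Subset V^+$ means that $V$ is open and relatively compact in $V^+$.

\section{Collapses of special cube complexes}
In this section $X$ is any special cube complex and $\Gamma=\pi_1(X)$. Our goal is Proposition \ref{identity}.

\subsection{Labels}
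Let $S$ be the set of hyperplanes of $X$. For $s\in S$, let $\lk(s)$ be the set of hyperplanes which cross $s$. Label each edge and each hyperplane of a cover of $X$ by the corresponding element of $S$. The edges at a vertex have distinct labels. By (S3) and the flag condition, a set of them spans a cube if and only if their labels pairwise cross.

Let $W$ be the right-angled Coxeter group generated by $S$, in which $s$ and $t$ commute when they cross. Let $Z$ be a cover of $X$, or a convex subcomplex of $\tX$. For a vertex $z$ of $Z$, let $zs$ be the other end of the $s$-edge of $Z$ at $z$ if there is one, and put $zs=z$ otherwise. If $s$ and $t$ cross, then an $s$-edge and a $t$-edge at a common vertex span a square of $Z$. So $z$ has a $t$-edge if and only if $zs$ has one, and $zst=zts$. We obtain a right action of $W$ on the vertex set $Z^0$.

\begin{lemma}\label{girth}
Let $R\geq1$, and let $B_v\subset\tX$ be the convex hull of the ball of radius $R$ about a vertex $v$. After replacing $X$ by a connected finite cover, the following holds for all $v$. Distinct hyperplanes meeting $B_v$ have distinct labels, and they cross whenever their labels cross.
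\end{lemma}
\begin{proof}
The complex $B=B_v$ is finite. Define a finite cover $X_B\to X$ with vertex set $X^0\times B^0$, by lifting the $s$-edge at $z$ to edges from $(z,b)$ to $(zs,bs)$. Squares lift because $W$ acts on $B^0$. The map $B\to X$, $b\mapsto\bar b$, lifts to $X_B$ by $b\mapsto(\bar b,b)$. Extend this lift to $\tX$.

For a hyperplane $H$ with label $s$ meeting $B$, let $E_H$ be the set of $s$-edges of $X_B$ at vertices $(z,b)$ such that $b$ lies on an edge of $B$ dual to $H$. If $t$ crosses $s$, then $bt$ also lies on such an edge. So $E_H$ is closed under passing to the opposite side of a square, and it contains every edge dual to the image of $H$ in $X_B$.

The sets $E_H$ are pairwise disjoint, so distinct $H$ have distinct images. If the images of $H$ and $H'$ cross in a square with corner $(z,b)$, then $b$ lies on edges dual to $H$ and $H'$ whose labels cross. Hence $H$ and $H'$ cross.

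There are finitely many $B_v$ modulo $\Gamma$. A regular finite cover of $X$ which dominates all the components of the corresponding $X_B$ has the required property.
\end{proof}

\begin{definition}
Let $X'$ and $X''$ be covers of $X$. A {\it collapse} $f:X'\to X''$ is a map of vertex sets such that:
\begin{enumerate}
\item the ends of each $s$-edge go either to a single vertex or to the ends of an $s$-edge, in which case the edge is called {\it visible};
\item opposite sides of a square are both visible or both invisible.
\end{enumerate}
\end{definition}

Thus we may speak of visible hyperplanes. A collapse extends to a cubical map, which on each cube forgets the invisible coordinates. Covering maps over $X$ are collapses, and a composite of collapses is a collapse.

Let $\pi:X'\to X$ be a finite cover and let $f:X'\to X$ be a collapse. For $\xi\in H^r(X)$ or $\xi\in H^1(X)^{\otimes r}$ put
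$$T_f(\xi)=\frac1{\deg\pi}\,\tr(f^*\xi).$$
This is an element of $\Hv^r(\Gamma)$ or of $K^r(\Gamma)$ respectively. {\it All identities between operators $T_f$ are asserted in both senses.} The operator $T_f$ is unchanged if we pull $f$ back to a cover of $X'$ of constant degree. It is a weighted average of the operators attached to the components of $X'$. Finally, $T_\pi(\xi)$ is just the image of $\xi$.

\subsection{Splicing}
Let $H$ be a hyperplane of a finite cover $X'$ of $X$. The ends of the edges dual to $H$ form two disjoint sets $H^-$ and $H^+$, the {\it sides} of $H$. Let $f_1$ and $f_2$ be collapses from $X'$ to the same target which agree on $H^-$.

Let $\nu:X^\sharp\to X'$ be the double cover with vertices $(z,i)$, $i=1,2$, in which exactly the edges over those dual to $H$ change $i$. Put
$$f(z,i)=f_i(z).$$
We say that a cube of $X^\sharp$ whose image is not crossed by $H$ has {\it type} $i$ if it lies in copy $i$. A cube whose image is crossed by $H$ has type $i$ if its vertices over $H^+$ lie in copy $i$. Since $f_1=f_2$ on $H^-$,
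\begin{equation}\label{type}
f=f_i\circ\nu\quad\mbox{on every cube of type }i.
\end{equation}
So $f$ is a collapse. We call it the {\it splice} of $f_1$ and $f_2$ along $H^-$.

\begin{lemma}\label{splice}
If the target is $X$, then $2T_f=T_{f_1}+T_{f_2}$.
\end{lemma}
\begin{proof}
Each cube of $X'$ has one lift of each type. By \eqref{type} we have $\nu_*f^*=f_1^*+f_2^*$ on cubical cochains. This proves the identity in cohomology.

Now let $a_1,\dots,a_r$ be integral $1$-cocycles on $X$. Put
$$b_k=\nu^*f_2^*a_k,\qquad d_k=\nu^*(f_1^*a_k-f_2^*a_k).$$
Write $d_k=\alpha_k+\beta_k$, where $\alpha_k$ is supported on the edges of type $1$ and $\beta_k$ on the edges of type $2$. In a square of type $i$, an edge of the other type has both ends over $H^-$, so $d_k$ vanishes on it. Therefore all the $\beta_k$ vanish on the sides of the squares of type $1$, and all the $\alpha_k$ vanish on the sides of the squares of type $2$.

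It follows that $\alpha_k$ and $\beta_l$ are cocycles, and that $e\mapsto x^{\alpha_k(e)}y^{\beta_l(e)}$ is a cocycle with values in $F_2$. So $\ell^*\alpha_k$ and $\ell^*\beta_l$ are disjoint for all $k,l$ and every lift $\ell$.

Expanding and using anticommutativity, we see that
$$\bigotimes_k(b_k+\alpha_k)+\bigotimes_k(b_k+\beta_k)\quad\mbox{and}\quad\bigotimes_k(b_k+\alpha_k+\beta_k)+\bigotimes_kb_k$$
have the same image in $K^r(\Gamma)$ under each $\ell^*$. Indeed, every term of their difference contains both an $\alpha$ and a $\beta$. Let $\xi=a_1\otimes\dots\otimes a_r$, and let $\iota$ be the deck involution of $\nu$. By \eqref{type}, the two tensors are $f^*\xi+\iota^*f^*\xi$ and $\nu^*f_1^*\xi+\nu^*f_2^*\xi$. Averaging over $\ell$ gives the lemma.
\end{proof}

\begin{definition}
Let $s\in S$. A collapse is {\it $s$-sparse} if the following holds. Whenever an edge path with pairwise distinct labels contains a visible $s$-edge, all its other visible edges have labels in $\lk(s)$. A collapse is {\it sparse} if it is $s$-sparse for every $s$.
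\end{definition}

If either of two collapses $f$ and $g$ is $s$-sparse, then so is $f\circ g$. For $g$, this is because edges visible for $f\circ g$ are visible for $g$. For $f$, it is because $g$ sends a path with distinct labels to a path with distinct labels.

\begin{proposition}\label{identity}
There are connected finite covers $X_i$ of $X$, sparse collapses $f_i:X_i\to X$ and rational numbers $\lambda_i$, finite in number, such that
$$T_{\rm id}=\sum_i\lambda_iT_{f_i}.$$
\end{proposition}
\begin{proof}
We treat the labels one after the other. By the preceding remark it suffices to prove the following. Let $s\in S$, and let $f:X'\to X$ be a collapse from a connected finite cover. Then $T_f$ is a linear combination of operators $T_{f\circ g}$, where each $g$ is an $s$-sparse collapse with target $X'$.

\medskip\noindent{\it Step 1: retractions.}
Let $\kappa:W\to W$ be the homomorphism which fixes the generators in $\lk(s)$ and kills the others. For vertices $v,v'$ of $\tX$, let $w(v,v')\in W$ be the product of the labels along an edge path from $v$ to $v'$. It does not depend on the path. Fix a lift $\ell:\tX\to X'$ and define
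$$\rho_v:\tX\to X',\qquad \rho_v(v')=\ell(v)\,\kappa(w(v,v')).$$
A $t$-edge at $v'$ is visible exactly when $t\in\lk(s)$ and $\rho_v(v')$ has a $t$-edge. This condition is the same on opposite sides of a square, so $\rho_v$ is a collapse.

The map $\gamma\mapsto w(v,\gamma v)$ is a homomorphism $\Gamma\to W$, and changing $v$ conjugates it. The elements $\gamma$ such that $\kappa(w(v,\gamma v))$ acts trivially on $(X')^0$ therefore form a finite index subgroup, which does not depend on $v$. It preserves every $\rho_v$. Hence $\ell$ and all the $\rho_v$ descend to a single connected finite cover $Z$ of $X$. Let $g_0:Z\to X'$ be the covering map induced by $\ell$.

Let $A_1,\dots,A_m$ be the sides of the hyperplanes of $Z$ labelled $s$. They are pairwise disjoint by (S2). For each side $A$, choose $v$ over a vertex of $A$, and let $\rho_A:Z\to X'$ be induced by $\rho_v$. Any two vertices of $A$ are joined by a path with labels in $\lk(s)$. Therefore
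\begin{equation}\label{rho}
\rho_A=g_0\mbox{ on }A,\quad\mbox{and all edges visible for $\rho_A$ have labels in }\lk(s).
\end{equation}
In particular $\rho_A$ is $s$-sparse, since it has no visible $s$-edge.

\medskip\noindent{\it Step 2: successive splices.}
For $0\leq k\leq m$ we construct a cover $Z_k\to Z$ and a collapse $g_k:Z_k\to X'$ with the following properties.
\begin{enumerate}[(a)]
\item The vertex set of $Z_k$ is a union of copies of $Z^0$, called sheets. Only $s$-edges join different sheets.
\item On one sheet, called principal, $g_k$ equals $g_0$. On each other sheet it equals some $\rho_A$.
\item The $s$-edges which start from the copies of $A_1,\dots,A_k$ in the principal sheet are invisible, and end outside that sheet.
\end{enumerate}
Begin with $Z_0=Z$. Given $Z_k$, the copy of $A=A_{k+1}$ in the principal sheet is a side $H^-$ of a hyperplane $H$ of $Z_k$. On it, $g_k$ agrees with the pull-back of $\rho_A$, by (b) and \eqref{rho}. Let $g_{k+1}$ be the splice of these two collapses along $H^-$, with $g_k$ taken first. The new principal sheet is the old one in copy $1$.

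Properties (a) and (b) are clear. The $s$-edges starting from $A$ in the new principal sheet end in copy $2$ and have type $2$. They are invisible by \eqref{type} and \eqref{rho}. The edges starting from $A_1,\dots,A_k$ are not dual to $H$, by (c), and so are unaffected. This gives (c) for $k+1$.

By Lemma \ref{splice},
$$T_{f\circ g_k}=2\,T_{f\circ g_{k+1}}-T_{f\circ\rho_{A_{k+1}}}.$$
So $T_f=T_{f\circ g_0}$ is a linear combination of $T_{f\circ g_m}$ and the $T_{f\circ\rho_A}$.

It remains to see that $g_m$ is $s$-sparse. By (c), a visible $s$-edge has both ends outside the principal sheet. A path with distinct labels which contains it has no other $s$-edge, so by (a) it never enters the principal sheet. By (b) and \eqref{rho}, its other visible edges have labels in $\lk(s)$.
\end{proof}

\section{Sparse collapses and quasiconvexity}
In this section $X$ is special and $\Gamma=\pi_1(X)$ is word-hyperbolic. We show that sparse collapses turn arbitrary subspaces into virtual retracts.

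\begin{definition}
Let $f:X'\to X$ be a collapse from a finite cover. A pair $V\Subset V^+$ of \'etale spaces over $X$ is {\it $f$-tame} if there are a finite cover $X''\to X'$ and an open embedding $f^*V\hookrightarrow X''$ over $X'$, such that every class in $H^1(f^*V)$ which comes from $H^1(V^+)$ extends to $X''$.
\end{definition}

\begin{proposition}\label{tame}
Let finitely many pairs $V\Subset V^+$ over $X$ be given. One can replace $X$ by a connected finite cover of a subdivision, and the pairs by their pull-backs, so that every pair is $f$-tame for every sparse collapse $f$.
\end{proposition}
\begin{proof}
{\it Step 1: the choice of $X$.}
For a vertex $z$ of $X$, let $D_z$ be its closed star in the cubical subdivision of $X$. Given a pair, cover the compact set $\overline V$ by finitely many open subsets of $V^+$ which embed in $X$. Subdivide $X$ so finely that, for each point of $\overline V$ and each $D_z$ containing its image, one of these open sets contains a section over $D_z$ through that point. Each open set contains at most one section over $D_z$. The union of these sections is therefore a compact set $C$ with
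$$V\subset C\subset V^+,$$
and $C$ is a finite union of sections over stars. We do this for all the pairs at once. The property of $C$ persists when we pull back to a finite cover.

Let $\tX_{1/2}$ be the cubical subdivision of $\tX$. Its $1$-skeleton is $\delta$-hyperbolic for some $\delta$. Fix an integer $L>8\delta+2$. Choose $R$ so large that every edge path of length at most $L$ in $\tX_{1/2}$ lies in some $B_v$. Replace $X$ by the cover given by Lemma \ref{girth}; this does not change $\tX$.

\medskip\noindent{\it Step 2: chambers.}
Let $f:X'\to X$ be sparse. We may assume that $X'$ is connected, and we identify its universal cover with $\tX$ by a lift. The visible hyperplanes cut $\tX$ into regions, whose closures we call {\it chambers}. A chamber is an intersection of closed half-spaces, so it is a convex subcomplex of $\tX_{1/2}$. The preimage in $\tX$ of a star $D_z$ under $f$ is a union of chambers. We claim that
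\begin{equation}\label{helly}
\mbox{the chambers which meet a given $B_v$ have a common vertex.}
\end{equation}

Let $H\neq H'$ be visible hyperplanes meeting $B_v$. Take edges of $B_v$ dual to them. We can choose an end of each edge so that the two chosen vertices are separated by both $H$ and $H'$. A geodesic between these vertices lies in $B_v$ and crosses no hyperplane twice. By Lemma \ref{girth} its labels are distinct. Since $f$ is sparse, the labels of $H$ and $H'$ cross. By Lemma \ref{girth} again, $H$ and $H'$ cross.

By the Helly property in $\tX_{1/2}$, some vertex $o$ of $\tX_{1/2}$ lies in $B_v$ and on all the visible hyperplanes which meet $B_v$. Every other visible hyperplane has all of $B_v$ on one side. So every chamber meeting $B_v$ contains $o$, which proves \eqref{helly}.

\medskip\noindent{\it Step 3: quasiconvexity.}
The space $C\times_XX'$ is a finite cube complex, with a locally injective map to the subdivision of $X'$. Let $C_0$ be one of its components, let $\tC$ be the universal cover of $C_0$, and let
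$$\varphi:\tC\to\tX_{1/2}$$
be the induced map. Then $\tC$ is a union of {\it tiles}, each of which is a section of $\varphi$ over a chamber. Since $\varphi$ is locally injective, two sections which agree at one point of a connected set agree on all of it. Intersections of chambers are convex. So if two tiles meet, they agree over the whole intersection of their chambers.

Let $c,c'$ be vertices of $\tC$ joined by a path of length at most $L$. Its image lies in some $B_v$. Choose a tile containing each edge of the path. By \eqref{helly}, all the corresponding chambers contain one vertex $o$. Consecutive tiles meet, so they have the same point over $o$. Hence the first and last tiles meet, and their union maps isomorphically onto the union of two chambers $P$ and $P'$.

The median of $\varphi(c)$, $\varphi(c')$ and $o$ lies in $P\cap P'$, by convexity. So $P\cup P'$ contains a geodesic from $\varphi(c)$ to $\varphi(c')$, and
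$$d(\varphi(c),\varphi(c'))=d(c,c').$$

Thus $\varphi$ sends geodesics to $(L-2)$-local geodesics. In a $\delta$-hyperbolic space, a non-constant $k$-local geodesic with $k>8\delta$ has distinct endpoints, and it is a quasigeodesic with constants depending only on $k$ and $\delta$ \cite[III.H.1.13, III.H.1.14]{BH}. So $\varphi$ is a quasi-isometric embedding, and it is injective on vertices. Being cubical and locally injective, it is injective.

It follows that $\Delta=\pi_1(C_0)$ is a quasiconvex subgroup of $\pi_1(X')$, and that $C_0$ embeds in $\tX/\Delta$.

\medskip\noindent{\it Step 4: conclusion.}
By (F2), $\Delta$ is separable and is a virtual retract. Since $C_0$ is compact, it embeds in a finite cover of $X'$ whose fundamental group retracts onto $\Delta$. Every class in $H^1(C_0)={\rm Hom}(\Delta,\QQ)$ extends to this cover.

Let $X''$ be the disjoint union of these covers, over all the components $C_0$. Then $f^*V\to X''$ is an injective local homeomorphism, hence an open embedding. The classes which come from $V^+$ are defined on $C\times_XX'$, so they extend to $X''$.
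\end{proof}

\section{Symbols on a finite complex}
In this section $X$ is any finite complex. We express its rational cohomology in terms of classes of degree one on \'etale spaces.

\subsection{The space of symbols}
Let $\cS^r(X)$ be the $\QQ$-vector space generated by the symbols
$$[V,\theta,u],\qquad V\mbox{ \'etale over }X,\quad\theta\in H^1_c(V),\quad u=(u_2,\dots,u_r)\in H^1(V)^{r-1},$$
subject to the following relations:
\begin{enumerate}[(R1)]
\item the symbol is linear in $\theta$, and is zero if some $u_i$ is zero;
\item $[V,\theta,\psi^*u]=[V',\psi_!\theta,u]$ for every map $\psi:V\to V'$ over $X$.
\end{enumerate}
By the projection formula there is a linear map
$${\rm cl}:\cS^r(X)\to H^r(X),\qquad[V,\theta,u]\mapsto q_!(\theta\cup u_2\cup\dots\cup u_r).$$
Symbols can be pulled back along maps of finite complexes, compatibly with ${\rm cl}$.

Let $\TT^r=(\RR/\ZZ)^r$, and let $e_1,\dots,e_r$ be the standard basis of $H^1(\TT^r)$. We first move the symbol of these classes into an open cell.

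\begin{lemma}\label{torus}
There is a symbol $[U,\theta,u]$, with $U$ open in the cell $(0,1)^r\subset\TT^r$, such that
$$[\TT^r,e_1,(e_2,\dots,e_r)]=[U,\theta,u]\quad\mbox{in }\cS^r(\TT^r).$$
\end{lemma}
\begin{proof}
We show by induction on $k$ that the left side equals
\begin{equation}\label{stage}
[U_k\times\TT^{r-k},\theta_k,(u_2,\dots,u_k,e_{k+1},\dots,e_r)].
\end{equation}
Here $U_k\subset(0,1)^k$ is an open set identified with $\TT^{k-1}\times\RR$, the class $\theta_k$ is pulled back from the generator of $H^1_c(\RR)$, and $u_2,\dots,u_k$ are pulled back from $\TT^{k-1}$. For $k=1$, take $U_1=(0,1)$ and use (R2).

For the inductive step, write $U_k\times\TT^1=\TT^{k-1}\times(\RR\times\TT^1)$. We work in the annulus $\RR\times\TT^1$. The other factors, and the classes defined on them, are carried along and omitted from the notation.

Let $P$ be the annulus minus the point $(0,\frac12)$. Its three ends have neighbourhoods
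$$N_+=(1,\infty)\times\TT^1,\qquad N_-=(-\infty,-1)\times\TT^1,$$
and a small punctured disc $N_0\subset\RR\times(0,1)$. Let $\eta_+,\eta_-,\eta_0$ be the compactly supported classes dual to their core circles. We coorient the first two by the $\RR$-coordinate and the third away from the puncture. The three circles bound a pair of pants, so
$$\eta_+=\eta_-+\eta_0\quad\mbox{in }H^1_c(P).$$
Choose $w\in H^1(P)$ which restricts to $e_{k+1}$ on $N_+$ and to $0$ on $N_-$. By (R1) and (R2),
\begin{align*}
[\RR\times\TT^1,\theta_k,e_{k+1}]&=[N_+,\eta_+,w]=[P,\eta_+,w]\\
&=[N_-,\eta_-,0]+[N_0,\eta_0,w]=[N_0,\eta_0,w].
\end{align*}
Since $N_0\cong\TT^1\times\RR$, this is \eqref{stage} for $k+1$, with $U_{k+1}=\TT^{k-1}\times N_0$ and $u_{k+1}=w$.
\end{proof}

\begin{proposition}\label{section}
There is a linear map $\sigma:H^r(X)\to\cS^r(X)$ such that ${\rm cl}\circ\sigma={\rm id}$ and
$$\sigma(a_1\cup\dots\cup a_r)=[X,a_1,(a_2,\dots,a_r)]$$
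for all $a_1,\dots,a_r\in H^1(X,\ZZ)$.
\end{proposition}
\begin{proof}
Identify $(0,1)^r$ with $\RR^r$, and put $S^r=\RR^r\cup\{\infty\}$. Take $U,\theta,u$ from Lemma \ref{torus}. Applying ${\rm cl}$ to that lemma shows that $\theta\cup u_2\cup\dots\cup u_r$ extends by zero to the standard generator $\omega$ of $H^r_c(\RR^r)$.

Let $\cC$ be the space of finite subsets of $\RR^\infty$ with labels in $S^r$, where points labelled $\infty$ are deleted. By Segal's theorem \cite{Se}, $\cC$ is weakly equivalent to $\Omega^\infty\Sigma^\infty S^r$. So $[X,\cC]$ is the stable cohomotopy group $\pi^r_s(X)$, and its addition is disjoint union. By Serre's finiteness theorem \cite{Ser}, the Hurewicz map $\pi^r_s(X)\otimes\QQ\to H^r(X)$ is an isomorphism.

Given $g:X\to\cC$, let $V$ be the space of pairs formed by a point $z\in X$ and a labelled point of $g(z)$. Then $q:V\to X$ is \'etale, and the label $\lambda:V\to\RR^r$ is a proper map. The Hurewicz image of $g$ is $q_!\lambda^*\omega$. Put
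$$\sigma(g)=[\lambda^{-1}(U),\lambda^*\theta,\lambda^*u].$$
By base change, ${\rm cl}(\sigma(g))=q_!\lambda^*\omega$. By (R1) and (R2), $\sigma$ is additive for disjoint unions.

We check that $\sigma(g)$ depends only on the homotopy class of $g$. A homotopy $(g_t)$ gives an \'etale space $V$ over $X\times[0,1]$, with slices $V_t$, and a proper map $\lambda:V\to\RR^r$. Represent $\theta$ with support in a compact set $E\subset U$. Fix $t_0$, and choose an open set $V'$ of $V_{t_0}$ with
$$V_{t_0}\cap\lambda^{-1}(E)\subset V'\Subset V_{t_0}\cap\lambda^{-1}(U).$$
Let $J$ be a sufficiently small compact interval which is a neighbourhood of $t_0$ in $[0,1]$. Lifting paths in the $t$-direction embeds $V'\times J$ in $\lambda^{-1}(U)$. Since $\lambda$ is proper, we may assume that the image contains the whole part of $\lambda^{-1}(E)$ which lies over $J$. By (R2),
$$\sigma(g_t)=[V',\lambda_t^*\theta,\lambda_t^*u]\qquad(t\in J).$$
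The classes $\lambda_t^*\theta\in H^1_c(V')$ and $\lambda_t^*u_i\in H^1(V')$ do not depend on $t\in J$. So $\sigma(g_t)$ is locally constant in $t$, hence constant.

We have thus defined a linear section $\sigma$ of ${\rm cl}$. Finally, let $a:X\to\TT^r$ satisfy $a^*e_i=a_i$. Let $g$ be the composite $X\to\TT^r\to S^r\subset\cC$, where the second map collapses the complement of the cell. Its Hurewicz image is $a_1\cup\dots\cup a_r$. By Lemma \ref{torus},
$$\sigma(g)=a^*[U,\theta,u]=[X,a_1,(a_2,\dots,a_r)].\qedhere$$
\end{proof}

\section{The cohomology ring of the tower}
In this section we realize the symbols of Section 5 in $K^\bullet(\Gamma)$ and prove the theorems of the introduction. Again $X$ is special and $\Gamma=\pi_1(X)$ is word-hyperbolic.

\subsection{Realization of symbols}
Let $f:X'\to X$ be a collapse, and let $V\Subset V^+$ be $f$-tame, with embedding $f^*V\subset X''$. Let $\theta\in H^1_c(V)$ and $u\in H^1(V^+)^{r-1}$. Pull $\theta$ back to $f^*V$ and extend it by zero to $\theta''\in H^1(X'')$. Choose extensions $u_i''\in H^1(X'')$ of the pull-backs of the $u_i$. Put
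$$\{V,\theta,u\}_f=\tr(\theta''\otimes u_2''\otimes\dots\otimes u_r'')\in K^r(\Gamma).$$
By base change and the projection formula,
\begin{equation}\label{class}
h\big(\{V,\theta,u\}_f\big)=\tr\big(f^*{\rm cl}[V,\theta,u]\big).
\end{equation}

\begin{lemma}\label{natural}
The element $\{V,\theta,u\}_f$ does not depend on the choices made. Moreover, let $V_1\Subset V_1^+$ and $V_2\Subset V_2^+$ be $f$-tame, and let $\psi:V_1\to V_2$ be a map over $X$. If $u^{(k)}\in H^1(V_k^+)^{r-1}$ satisfy $u^{(1)}=\psi^*u^{(2)}$ on $V_1$, then
$$\{V_1,\theta,u^{(1)}\}_f=\{V_2,\psi_!\theta,u^{(2)}\}_f.$$
\end{lemma}
\begin{proof}
First fix $X''$, and let $b\in H^1(X'')$ vanish on $f^*V$. After scaling, we may assume that $\theta$ and $b$ are integral. The class $\theta''$ is represented by a map $X''\to\TT^1$ which is zero outside a compact subset $E$ of $f^*V$. A map $X''\to\TT^1$ representing $b$ lifts to $\RR$ over $f^*V$. Using a cut-off function we may therefore make it zero on $E$.

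The pair of maps now takes values in $\TT^1\vee\TT^1$, whose fundamental group is $F_2$. So $\ell^*\theta''$ and $\ell^*b$ are disjoint for every lift $\ell$. By anticommutativity, $\{V,\theta,u\}_f$ does not depend on the extensions $u_i''$.

Now choose embeddings $f^*V_k\subset X_k''$ and extensions of $u^{(k)}$, for $k=1,2$. Using $\psi$, embed $f^*V_1$ in the fibre product $X_3''=X_1''\times_{X'}X_2''$. The extensions chosen on $X_1''$ and on $X_2''$ both pull back to extensions of $u^{(1)}$ on $X_3''$. By the first part of the proof, they give the same element of $K^r(\Gamma)$. By \eqref{projection}, the first gives the left side of the asserted equality and the second gives the right side. The case $\psi={\rm id}$ shows the independence of $X''$.
\end{proof}

Clearly $\{V,\theta,u\}_f$ is linear in $\theta$, and it vanishes if some $u_i$ does. For $V=V^+=X$ we can take $X''=X'$, so that
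\begin{equation}\label{global}
\{X,a_1,(a_2,\dots,a_r)\}_f=\tr\big(f^*(a_1\otimes\dots\otimes a_r)\big).
\end{equation}

\subsection{Proof of Theorem \ref{main}}
In degree zero both rings are $\ZZ$. Neither ring changes when we pass to a finite index subgroup. By (F1) we may assume that $\Gamma=\pi_1(X)$ with $X$ special, and we may replace $X$ by connected finite covers and subdivisions at will.

\medskip\noindent{\it Surjectivity.}
Let $c\in\Hv^r(\Gamma)$. We may assume that $c\in H^r(X)$. By Proposition \ref{section}, $c$ is a finite sum of classes ${\rm cl}[V^+,\theta,u]$. Each $\theta$ comes from $H^1_c(V)$ for some $V\Subset V^+$. Apply Proposition \ref{tame} to these pairs. By \eqref{class}, $T_f(c)$ then lies in the image of $h$ for every sparse collapse $f$. By Proposition \ref{identity}, so does $c$.

\medskip\noindent{\it Injectivity.}
Let an element of the kernel of $h$ be given. We may assume that it is the image of a tensor
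$$\xi=\sum_k a_{k,1}\otimes\dots\otimes a_{k,r},\qquad a_{k,i}\in H^1(X,\ZZ).$$
Restriction to a finite cover is injective on rational cohomology, so $\xi$ has cup product zero in $H^r(X)$. By Proposition \ref{section},
\begin{equation}\label{zero}
\sum_k[X,a_{k,1},(a_{k,2},\dots,a_{k,r})]=0\quad\mbox{in }\cS^r(X).
\end{equation}
This equality is a consequence of finitely many relations (R1) and (R2), among finitely many symbols.

The group $H^1_c(V)$ is the direct limit of the groups $H^1_c(V_0)$ for $V_0\Subset V$. For each symbol $[V,\theta,u]$ involved, choose $V_0\Subset V$ and $\theta_0\in H^1_c(V_0)$ mapping to $\theta$. When $V=X$, take $V_0=X$. Each linear relation among the classes $\theta$ holds for the corresponding $\theta_0$ in some larger relatively compact open subset of $V$. Likewise, for each relation (R2), there is a relatively compact open subset of $V'$ which contains $\psi(V_0)$ and $V_0'$, and in which $\psi_!\theta_0=\theta_0'$. This gives finitely many pairs in all. Apply Proposition \ref{tame} to them.

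Let $f$ be a sparse collapse. Assign to each symbol involved the element $\{V_0,\theta_0,u\}_f$ of $K^r(\Gamma)$. By Lemma \ref{natural}, this assignment respects all the relations used. So \eqref{zero} and \eqref{global} give $\tr(f^*\xi)=0$, that is, $T_f(\xi)=0$. By Proposition \ref{identity}, the image of $\xi$ in $K^r(\Gamma)$ is zero.
\qed

\subsection{Proofs of Theorems \ref{generators} and \ref{relations}}
The manifold $Y$ is aspherical, and $\Gamma=\pi_1(Y)$ is word-hyperbolic and cubulated \cite{BHW,BW}. So Theorem \ref{main} applies, and $\Hv^\bullet(\Gamma)=\varinjlim H^\bullet(Y',\ZZ)$.

Every class in $H^1(Y',\ZZ)$ is dual to a hypersurface, and the cup product is dual to transverse intersection. Two disjoint hypersurfaces define a map $Y'\to\TT^1\vee\TT^1$, by collapsing the complement of their collars. Conversely, a homomorphism $\pi_1(Y')\to F_2$ is induced by such a map, and the preimages of regular values on the two circles are disjoint hypersurfaces. The two notions of disjointness therefore agree. This proves Theorem \ref{relations}.

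Since $H^\bullet(Y,\ZZ)$ is finitely generated, the surjectivity of $h$ gives a single cover $Y'$ as in Theorem \ref{generators}. The second assertion of that theorem follows by applying the transfer from $Y'$ to $Y$.
\qed

\subsection{More applications}
Let $Y$ be a closed hyperbolic manifold with cubulated fundamental group $\Gamma$. The isomorphism $h$ is equivariant for the commensurator of $\Gamma$. Taking $\Gamma$-invariants gives a description of the cohomology of $Y$ itself.

\begin{corollary}
For $r\geq1$ we have $H^r(Y,\QQ)\cong K^r(\Gamma)^\Gamma$, compatibly with Hecke operators. Moreover, there is a finite cover $Y'$ such that the transfer of every non-zero class in $H_r(Y,\QQ)$ has non-zero image in the homology of the Albanese torus of $Y'$.
\end{corollary}
\begin{proof}
The first assertion holds because $\Hv^r(\Gamma)^\Gamma=H^r(Y,\QQ)$. The second is dual to Theorem \ref{generators}, whose proof applies to $Y$.
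\end{proof}

Totally geodesic hypersurfaces have convex cocompact fundamental groups. Our generators can be chosen to keep a weak form of this property. In dimension three, Liu and Markovic \cite{LM} prove a stronger statement.

\begin{proposition}\label{thin}
The $\QQ$-vector space $\Hv^1(\Gamma)$ is spanned by the classes of connected hypersurfaces $\Sigma$ in finite covers of $Y$, such that $\pi_1(\Sigma)$ maps into a convex cocompact subgroup of infinite index in $\Gamma$.
\end{proposition}
\begin{proof}
Pass to a special cube complex $X$ on which the given class $a$ is represented by a map $X\to\TT^1$. Let $V\Subset V^+$ be the preimages of two nested open arcs. Then $a$ comes from $H^1_c(V)$ and vanishes on $V^+$. Apply Proposition \ref{tame} to this pair. By Proposition \ref{identity}, $a$ is a linear combination of classes $\tr(f^*a)$, where $f:X'\to X$ is sparse, $X'$ is connected and $f^*a\neq0$.

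By the proof of Proposition \ref{tame}, $\tr(f^*a)$ is a sum of classes of the following kind. Each is given by a map from a connected finite cover $X''$ to $\TT^1$, which is zero outside an embedded complex $C_0$ with quasiconvex fundamental group $\Delta$. The non-zero class $f^*a$ vanishes on $\Delta$, so $\Delta$ has infinite index.

Compose this map with a homotopy equivalence $Y''\to X''$, where $Y''$ is the corresponding cover of $Y$. After a small smoothing, the preimage of a regular value near $\frac12$ is a hypersurface which maps into $C_0$. Its components have the required property, since quasiconvex subgroups of $\Gamma$ are convex cocompact.
\end{proof}

\begin{remark}
Theorem \ref{main} shows that $\Hv^\bullet(\Gamma)\otimes\QQ$ is a quadratic algebra. We do not know whether it is Koszul.
\end{remark}

\end{document}
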